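\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\newtheorem{exam}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Gb}{\mathbb{G}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\fab}{\textup{f-ab}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Spec}{Spec}

\title{Brauer and Descent Obstructions on Open Covers via Norms}
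\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setlength{\baselineskip}{16pt}

\section*{Abstract}

In 2020, Corwin and Schlank showed that every variety over a totally real or imaginary quadratic field has a finite Zariski open cover on whose members finite abelian descent cuts out exactly the rational points among the finite adelic points. We give a short elementary proof, which takes norms down to $\Qb$ and interpolates a characteristic polynomial. It uses no finiteness of class numbers, no unit theorem, and no case distinction. The proof works over every number field, so it also establishes the general statement that they conjectured. We then obtain the corresponding result for the Brauer--Manin obstruction directly from cyclotomic reciprocity.

\tableofcontents

\part{Introduction and Setup}

\section{Introduction}

A standard way to show that a variety $X$ over a number field $k$ has no rational points is to find an empty set lying between $X(k)$ and the set $X(\Ab_k)$ of adelic points. The Brauer--Manin set $X(\Ab_k)^{\Br}$ of \cite{Man71} often serves this purpose. Skorobogatov \cite{Sko99} found a variety for which it does not, and Poonen \cite{Poo10} found one for which even the smaller \'etale Brauer--Manin set does not.

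Corwin and Schlank \cite{CS20} proposed applying the known obstructions to the members of an open cover of $X$. They proved that a fine enough cover accounts for the rational points exactly when $k$ is totally real or imaginary quadratic \cite[Theorem 3.3]{CS20}, and they conjectured that no hypothesis on $k$ is needed \cite[Conjecture 3.4]{CS20}.

In this paper, we give a simpler proof of their theorem, and that proof makes no use of the hypothesis on $k$. The full statement is Theorem \ref{thm:main}. Here is one consequence:

\begin{cor}[of Theorem \ref{thm:main}]\label{cor:empty}
Let $k$ be any number field, and let $X$ be a $k$-variety without rational points. Then $X$ is a finite union of affine open subsets $V$ satisfying $V(\Ab_k)^{\Br}=\emptyset$.
\end{cor}

The earlier proofs all look for a torus $T$ over $k$ whose rational points are discrete in its finite adelic points. They take $\Gb_m$ if $k$ is $\Qb$ or imaginary quadratic, and the norm one torus of a totally imaginary quadratic extension if $k$ is totally real. These tori were used by Stix \cite[Propositions 2 and 3]{Sti15} for Galois sections, and by Liu and Xu \cite[\S 3]{LX15} for the Brauer--Manin obstruction. In \cite[\S\S 4--5]{CS20}, Borel's theorem on the finiteness of class numbers places the finite abelian descent set of $T$ in the closure of $T(k)$, and finiteness of the group of integral points shows that $T(k)$ is closed. The torus is then identified with an open subset of $\Pb^1$, and pieces of $X$ are moved into its powers by automorphisms of $(\Pb^1)^n$. The passage to the Brauer--Manin set goes through the \'etale homotopy comparison theorems of \cite{HS13}.

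Our proof does its arithmetic over $\Qb$. If an adelic point $P$ survives finite abelian descent and $g$ is an invertible function, then the norm from $k$ to $\Qb$ of the finite idele $g(P)$ is a rational number. This follows from unique factorization in $\Zb$ and Euler's theorem. One norm does not determine $g(P)$, but on a small open set we can invert $d=[k:\Qb]$ integer translates of a given function at once. Their norms are $d$ values of one characteristic polynomial, so the value of the function has rational trace. Finitely many such traces determine the coordinates of $P$.

Each ingredient is classical. In particular, Lemma \ref{lemma:ideles} is an elementary form of the known case of $\Gb_m$ over $\Qb$. The use of Kummer torsors follows \cite[Lemma 5.1]{CS20}, and explicit covers made from disjoint sets of punctures appear in \cite[Proposition 11.5]{BGN+26}, where the section conjecture is assumed. What is new here, to our knowledge, is the recovery of the adelic point from norms of translates.

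Sections \ref{sec:obstructions} and \ref{sec:results} give the definitions and the precise statement. Part \ref{part:norms} contains the proofs: Sections \ref{sec:setup} and \ref{sec:fab} are the whole proof for finite abelian descent, and Section \ref{sec:brauer} treats the Brauer--Manin obstruction. No result of the papers cited above is used in them. Part \ref{part:examples} writes out the open sets for the line.

\subsection{Notation and Conventions}

Throughout, $k$ is a number field of degree $d$, and $e_1,\dots,e_d$ is a fixed basis of $k$ over $\Qb$. A variety is a separated scheme of finite type over $k$. It need not be smooth, reduced, or connected. Cohomology is \'etale.

We write $\Ab_k$ for the adeles and $\Ab_k^f$ for the finite adeles of $k$. We have $\Ab_k^f=k\otimes_\Qb\Ab_\Qb^f$, a free module of rank $d$ over $\Ab_\Qb^f$. For $x\in\Ab_k^f$, the norm $\Nm(x)$ and trace $\Tr(x)$ in $\Ab_\Qb^f$ are the determinant and trace of multiplication by $x$ on this module. They extend the usual maps $k\to\Qb$. We use the same notation for $\Ab_k=k\otimes_\Qb\Ab_\Qb$. Fields are embedded diagonally in their rings of adeles.

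If $V$ is an affine variety, a point $P\in V(\Ab_k^f)$ is a $k$-algebra homomorphism $\Oc(V)\to\Ab_k^f$, written $g\mapsto g(P)$. In particular, $g(P)$ is a finite idele when $g$ is a unit. The same applies to $V(\Ab_k)$ and ideles.

\section{Obstructions to Rational Points}\label{sec:obstructions}

The definitions in this section agree with those of \cite[\S 2]{CS20}.

\subsection{Descent and Brauer Obstructions}

Let $F$ be a contravariant functor from $k$-schemes to sets. A point $(P_v)\in X(\Ab_k)$ \emph{survives} a class $A\in F(X)$ if the family of pullbacks $(A(P_v))_v$ lies in the image of $F(k)\to\prod_v F(k_v)$. A rational point survives every class.

\begin{defn}
The \emph{finite abelian descent set} $X(\Ab_k)^{\fab}$ consists of the adelic points that survive every class in $H^1(X,G)$, for every finite commutative $k$-group scheme $G$. The \emph{Brauer--Manin set} $X(\Ab_k)^{\Br}$ consists of those that survive every class in $H^2(X,\Gb_m)$.
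\end{defn}

\subsection{Very Strong Approximation}

From now on, $\omega$ stands for either $\fab$ or $\Br$. We write $X(\Ab_k^f)^\omega$ for the image of $X(\Ab_k)^\omega$ in $X(\Ab_k^f)$. It contains $X(k)$.

\begin{defn}
The variety $X$ satisfies \emph{very strong approximation}, or \emph{is VSA}, for $\omega$ if $X(\Ab_k^f)^\omega=X(k)$.
\end{defn}

In \cite{CS20}, this is called VSA for $(\omega,f,k)$.

\section{Statement of Results}\label{sec:results}

We answer the following form of \cite[Question 3.2]{CS20}.

\begin{quest}
Can every $k$-variety be covered by finitely many open subsets that are VSA?
\end{quest}

\begin{thm}[Theorem \ref{thm:cover} and Propositions \ref{prop:fab} and \ref{prop:brauer}]\label{thm:main}
Let $k$ be a number field and $X$ a $k$-variety. Then $X$ has a finite cover by affine open subsets $V$ such that
\[
V(k)=V(\Ab_k^f)^{\fab}=V(\Ab_k^f)^{\Br}.
\]
\end{thm}

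The first equality is \cite[Theorem 3.3]{CS20} when $k$ is totally real or imaginary quadratic, and \cite[Conjecture 3.4]{CS20} in general. Corollary \ref{cor:empty} follows at once: if $X(k)=\emptyset$, then each $V(\Ab_k)^{\Br}$ has empty image in $V(\Ab_k^f)$ and is therefore empty.

\begin{rem}
The finite solvable descent, finite descent, and descent sets lie between $V(k)$ and $V(\Ab_k)^{\fab}$, and the \'etale Brauer--Manin set lies between $V(k)$ and $V(\Ab_k)^{\Br}$. The same cover therefore works for all of them. The equalities also persist after projecting further to any nonempty set of finite places. In particular, \cite[Theorem 3.5]{CS20} holds without its assumption of the section conjecture.
\end{rem}

\part{Main Result via Norms}\label{part:norms}

\section{General Setup}\label{sec:setup}

We first reduce the theorem to a statement about norms. This step is linear algebra.

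\begin{lemma}\label{lemma:interpolation}
Let $J$ be a set of $d$ integers, and let $x\in\Ab_k^f$. If
\[
\Nm(j-e_ix)\in\Qb\qquad\text{for all }j\in J\text{ and }1\le i\le d,
\]
then $x\in k$.
\end{lemma}

\begin{proof}
Fix $i$. Multiplication by $e_ix$ has characteristic polynomial
\[
F(T)=T^d-\Tr(e_ix)\,T^{d-1}+\cdots\ \in\ \Ab_\Qb^f[T],
\]
and $F(j)=\Nm(j-e_ix)$. So $F(T)-T^d$ has degree less than $d$ and takes rational values on $J$. The Vandermonde matrix of $J$ is invertible over $\Qb$, so the coefficients of this polynomial are $\Qb$-linear combinations of those values. In particular, $\Tr(e_ix)\in\Qb$.

Let $e_1^*,\dots,e_d^*\in k$ be the dual basis for the trace form, and write $x=\sum_i r_ie_i^*$ with $r_i\in\Ab_\Qb^f$. Then $r_i=\Tr(e_ix)\in\Qb$, so $x\in k$.
\end{proof}

\begin{defn}
The obstruction $\omega$ \emph{has rational norms} if $\Nm(g(P))\in\Qb$ for every affine $k$-variety $V$, every $g\in\Oc(V)^\times$, and every $P\in V(\Ab_k^f)^\omega$.
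\end{defn}

\begin{thm}\label{thm:cover}
Every $k$-variety $X$ has a finite affine open cover whose members are VSA for each $\omega$ that has rational norms.
\end{thm}

\begin{proof}
Since $X$ is a finite union of affine open subsets, we may assume that it is affine. Let $t_1,\dots,t_m$ generate the $k$-algebra $\Oc(X)$. For a set $J$ of $d$ integers, put
\[
h_J=\prod_{l=1}^m\ \prod_{i=1}^d\ \prod_{j\in J}\,(j-e_it_l),
\qquad
V_J=\Spec\Oc(X)[1/h_J]\subseteq X.
\]
Choose $md+1$ pairwise disjoint such sets $J$. At any point of $X$, the values of the $md$ functions $e_it_l$ meet at most $md$ of these sets. Hence the corresponding $V_J$ cover $X$.

Suppose that $\omega$ has rational norms, and let $P\in V_J(\Ab_k^f)^\omega$. Each factor of $h_J$ is a unit on $V_J$, so $\Nm(j-e_it_l(P))\in\Qb$ for all $l$, all $i$, and all $j\in J$. By Lemma \ref{lemma:interpolation}, every $t_l(P)$ lies in $k$. Then $h_J(P)$ lies in $k$, and it is nonzero because it is a finite idele. Thus the homomorphism $P\colon\Oc(X)[1/h_J]\to\Ab_k^f$ takes values in $k$, which means that $P\in V_J(k)$.
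\end{proof}

\section{The Result for Finite Abelian Descent}\label{sec:fab}

\begin{lemma}\label{lemma:ideles}
Let $u$ be a finite idele of $\Qb$. Suppose that for every $n\ge1$, we can write $u=ab^n$ with $a\in\Qb^\times$ and $b$ a finite idele of $\Qb$. Then $u\in\Qb^\times$.
\end{lemma}

\begin{proof}
Unique factorization gives $(\Ab_\Qb^f)^\times=\Qb_{>0}\times\Zh^\times$. Let $w$ be the component of $u$ in $\Zh^\times$. Projection to $\Zh^\times$ sends $\Qb^\times$ to $\{\pm1\}$, so $w\in\pm(\Zh^\times)^n$ for every $n$. Taking $n=\varphi(M)$, Euler's theorem gives $w\equiv\pm1\pmod M$ for every $M\ge1$. If we had $w\not\equiv1\pmod{M_1}$ and $w\not\equiv-1\pmod{M_2}$, this would fail for $M=M_1M_2$. Hence $w=1$ or $w=-1$, and $u\in\Qb^\times$.
\end{proof}

\begin{prop}\label{prop:fab}
Finite abelian descent has rational norms.
\end{prop}

\begin{proof}
Let $g\in\Oc(V)^\times$, let $P\in V(\Ab_k^f)^{\fab}$, and let $n\ge1$. The equation $y^n=g$ defines a $\mu_n$-torsor over $V$. Under the Kummer isomorphism $H^1(k_v,\mu_n)=k_v^\times/(k_v^\times)^n$, its pullback along $P_v$ is the class of $g(P_v)$. By hypothesis, these classes come from a single element of $H^1(k,\mu_n)=k^\times/(k^\times)^n$. So there are $a\in k^\times$ and $b_v\in k_v^\times$ with $g(P_v)=ab_v^n$ for all finite $v$.

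For almost all $v$, both $g(P_v)$ and $a$ are $v$-adic units, and then so is $b_v$. Thus $b=(b_v)$ is a finite idele of $k$, and
\[
\Nm(g(P))=\Nm(a)\Nm(b)^n.
\]
As $n$ was arbitrary, Lemma \ref{lemma:ideles} shows that $\Nm(g(P))\in\Qb$.
\end{proof}

Together with Theorem \ref{thm:cover}, this proves the theorem of Corwin and Schlank, over every number field.

\section{The Result for the Brauer--Manin Obstruction}\label{sec:brauer}

We check directly that the same cover works for $\Br$, so that no comparison between obstructions is needed. For a finite abelian extension $L/K$ of number fields, let $\theta_v\colon K_v^\times\to\Gal(L/K)$ be the local reciprocity maps, and let $\theta_{L/K}=\prod_v\theta_v$ be the Artin map on $\Ab_K^\times$. We use the following standard facts, in which $\zeta$ is a root of unity.

\begin{enumerate}
\item[(a)] Let $\chi\colon\Gal(L/k)\to\Qb/\Zb$ be a character, with coboundary $\delta\chi\in H^2(k,\Zb)$. For $a\in k_v^\times$, the class $a\cup\delta\chi\in\Br(k_v)$ has invariant $\chi(\theta_v(a))$ \cite[Ch.~VI, \S 2]{CF67}.
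\item[(b)] The local invariants of an element of $\Br(k)$ sum to zero \cite[Ch.~VII, \S 10]{CF67}.
\item[(c)] For $a\in\Ab_k^\times$, the restriction of $\theta_{k(\zeta)/k}(a)$ to $\Qb(\zeta)$ is $\theta_{\Qb(\zeta)/\Qb}(\Nm(a))$ \cite[Ch.~VII, \S 4]{CF67}.
\item[(d)] If $u=qrw$ in the decomposition $\Ab_\Qb^\times=\Qb^\times\times\Rb_{>0}\times\Zh^\times$, then $\theta_{\Qb(\zeta)/\Qb}(u)$ sends $\zeta$ to $\zeta^{w^{-1}}$ \cite[Ch.~VII, \S 5]{CF67}.
\end{enumerate}

\begin{prop}\label{prop:brauer}
The Brauer--Manin obstruction has rational norms.
\end{prop}

\begin{proof}
Let $g\in\Oc(V)^\times$ and $P\in V(\Ab_k)^{\Br}$, and write $\Nm(g(P))=qrw$ as in (d). It suffices to show that $w=1$, for then the finite part of $\Nm(g(P))$ is $q\in\Qb^\times$.

Let $\zeta$ be a root of unity and $\chi$ a character of $\Gal(k(\zeta)/k)$. The point $P$ survives the class $g\cup\delta\chi\in H^2(V,\Gb_m)$, so (b) and (a) give
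\[
0=\sum_v\inv_v\bigl(g(P_v)\cup\delta\chi\bigr)=\chi\bigl(\theta_{k(\zeta)/k}(g(P))\bigr).
\]
This holds for every $\chi$, so $\theta_{k(\zeta)/k}(g(P))$ is the identity. By (c) and (d), we get $\zeta^{w^{-1}}=\zeta$. Since $\zeta$ was arbitrary, $w=1$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\part{Examples}\label{part:examples}

\section{Open Subsets of the Line}

\begin{exam}\label{exam:line}
Take $X=\Spec k[t]$ and $J=\{0,\dots,d-1\}$ in the proof of Theorem \ref{thm:cover}. We find that
\[
\Pb^1_k\setminus\bigl(\{0,\infty\}\cup\{\,j/e_i : 1\le j\le d-1,\ 1\le i\le d\,\}\bigr)
\]
is VSA for $\fab$ and for $\Br$. For $k=\Qb$, this curve is $\Gb_m$. For $k=\Qb(\alpha)$ with $\alpha^3=2$, which is neither totally real nor imaginary quadratic, the basis $1,\alpha^{-1},\alpha^{-2}$ gives
\[
\Pb^1_k\setminus\{0,\ 1,\ 2,\ \alpha,\ 2\alpha,\ \alpha^2,\ 2\alpha^2,\ \infty\}.
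\]
\end{exam}

\begin{rem}
Lemma \ref{lemma:ideles} is false with $k$ in place of $\Qb$ whenever $k$ has a unit $\varepsilon$ of infinite order. Indeed, each finite idele $\varepsilon^s$ with $s\in\Zh$ is an integral power of $\varepsilon$ times an $n$th power, for every $n$. These ideles form an infinite profinite group, which is uncountable and so is not contained in $k^\times$. This is why $\Gb_m$ alone cannot be used over a general field. Such ideles do no harm in our proof, because their norms are $\pm1$.
\end{rem}

\begin{rem}
The number of punctures in Example \ref{exam:line} grows with $d$. Corwin and Schlank also make the sharper prediction that $\Pb^1_k\setminus\{0,1,\infty\}$ is itself VSA for $\fab$ over every number field \cite[Conjecture 7.2]{CS20}. We do not prove this, and Theorem \ref{thm:main} does not depend on it.
\end{rem}

\end{document}
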